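\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Pn}{\PP^n}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\M}{\mathfrak M}
\newcommand{\Q}{\mathfrak Q}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\lra}{\longrightarrow}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\pf}{{\it Proof:} }
\newcommand{\eop}{\hfill$\square$}
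\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title{Irreducibility of the Spaces of Higher-Genus Curves\\
on a General Fano Hypersurface of Index at Least Three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $X\subset\Pn$ be a general complex hypersurface of degree $d$, with $3\le d\le n-2$.
We prove that the space of degree-$e$ maps to $X$ from any smooth curve of genus $g\ge1$
is irreducible and of the expected dimension whenever $(n+1-d)e\ge8n^2g$.
The same holds for the Hilbert scheme of smooth genus-$g$ degree-$e$ curves in~$X$.
The upper bound on $d$ is sharp, and so is the linear growth in $g$ of the bound on~$e$.
In arbitrary genus, irreducibility was previously known for $n$ exponentially large in~$d$,
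while the dimension was known for $d\le n-2$ and $e$ above a quadratic function of~$g$.
The proof also gives an explicit bound, valid in every degree,
on the dimension of the locus of obstructed maps.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{intro_sec}

\subsection{Background and Applications}
\label{back_subs}

Let $X\subset\Pn$ be a smooth complex hypersurface of degree $d\le n$.
It is a Fano variety of index
$$r=n+1-d.$$
If $B$ is a smooth connected projective curve of genus~$g$, every irreducible component of
the scheme $\Mor_e(B,X)$ of degree-$e$ maps from $B$ to $X$ has dimension at least
\begin{equation}\label{mu_e}
\mu(e)=re+(n-1)(1-g).
\end{equation}
The first questions about this scheme are whether its dimension equals~$\mu(e)$
and how many components it has.
The Geometric Manin's Conjecture of~\cite{LT}, which is extended to positive genus in~\cite{LRT},
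addresses both. For large~$e$, it predicts a single component, apart from those
produced by certain ``accumulating'' subvarieties and covers of~$X$.

In genus zero, Riedl and Yang~\cite{RY} proved that the space of rational curves of each degree on
a general $X$ is irreducible and of the expected dimension if $d\le n-2$.
This extended the results of \cite{HRS} and~\cite{BK}.
Less is known in positive genus.
Hase-Liu~\cite{HL1} adapted the circle method of~\cite{BV} to show that $\Mor_e(B,X)$ is
irreducible and of dimension $\mu(e)$ for every smooth~$X$ and large~$e$,
provided $n$ is exponentially large in~$d$.
He also ruled out accumulating maps to general hypersurfaces with $d\le n/4+3/2$ in~\cite{HL2}.
Recently, Jovinelly, Lehmann, and Riedl~\cite{JLR} showed that a general hypersurface with
$d\le n-2$ has no accumulating subvarieties.
By \cite[Corollary~1.11]{JLR}, the general point of each component of $\Mor_e(B,X)$ is then
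a free map once $e$ exceeds a quadratic function of~$g$.
This determines the dimension of the components, but not their number.
To our knowledge, irreducibility in arbitrary genus has remained open
outside of the exponential range.

We show in this paper that there is exactly one component throughout the range $3\le d\le n-2$,
and that a bound on $e$ linear in $g$ suffices.
A single Zariski open set of hypersurfaces works for all $g$, $B$, and~$e$.
It follows that the smooth curves in $X$ of a given genus and large degree form
an irreducible family.
Spaces of positive-genus maps to $X$ need not be smooth in large degree~\cite{HLM}.
However, we find that the codimension of the singular locus of $\Mor_e(B,X)$ grows
at least linearly in~$e$, with an explicit slope.
In particular, this scheme is locally factorial.

We work over~$\C$. Dimensions of Deligne-Mumford stacks are those of their coarse moduli spaces.
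Irreducible components and other closed subsets carry their reduced structures.

\subsection{Description of the Main Results}
\label{descr_subs}

From now on, we assume that $3\le d\le n-2$. Thus, $n\ge5$ and $3\le r\le n-2$. Let
$$V=\C^{n+1},\qquad \cP=\PP(\Sym^dV^*),\qquad
E=\Big\lfloor\frac{n-1}{r}\Big\rfloor\ge1.$$
For $F\in\cP$, let $X_F\subset\Pn$ be the corresponding hypersurface.
A point $x\in X_F$ is singular if $dF$ vanishes there.
We write $\hat x\in V$ for a nonzero vector over a point $x\in\Pn$ and
$\wh W\subset V$ for the cone over a closed subset $W\subset\Pn$.

The generality of $X$ enters our argument through finitely many conditions on
rational curves of degree at most~$E$.
A {\it flag of codimension~$k$} is a pair $(x,\La)$, where $x\in\Pn$ and
$\La\subset V$ is a linear subspace of codimension~$k$ containing~$\hat x$.
It is {\it tangent} to $F$ if $dF_{\hat x}$ vanishes on~$\La$; this implies that $x\in X_F$.
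For $e\ge1$, let
\begin{equation}\label{A_e}
A_e(F,x,\La)=\big\{s=\hat x+v_1z+\ldots+v_ez^e\in V[z]:~v_1\in\La,~F(s)=0\big\}.
\end{equation}
If $(x,\La)$ is tangent to~$F$, this subset of $\La\times V^{e-1}$ is cut out by
the coefficients of $z^2,\ldots,z^{de}$ in~$F(s)$.
Its components thus have dimension at least $re+1-k$.
We say that $F$ is {\it $e$-regular} at a tangent flag $(x,\La)$ if
$$\dim A_e(F,x,\La)=re+1-k.$$

\begin{dfn}
\label{adm_dfn}
A smooth hypersurface $X_F$ is {\tt admissible} if for every $e=1,\ldots,E$\\
(A1) $F$ is $e$-regular at every tangent flag of codimension one;\\
(A2) the tangent flags of codimension two at which $F$ is not $e$-regular form a set of
dimension at most $n-3$.
\end{dfn}

Let $\M_g(X,e)$ be the moduli stack of degree-$e$ maps from smooth connected genus-$g$ curves to~$X$.
It contains the Hilbert scheme $H_g(X,e)$ of smooth connected genus-$g$ degree-$e$ curves
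in~$X$ as an open substack.

\begin{thm}
\label{main_thm}
Suppose $3\le d\le n-2$ and $r=n+1-d$.\\
(1) All hypersurfaces in a nonempty Zariski open subset of $\cP$ are admissible.\\
Suppose in addition that $X$ is admissible, $g\ge1$, and $re\ge8n^2g$.\\
(2) For every smooth connected projective curve $B$ of genus~$g$, the scheme $\Mor_e(B,X)$ is
nonempty, irreducible, and of dimension $re+(n-1)(1-g)$.
It is a reduced, locally factorial, local complete intersection.\\
(3) The spaces $\M_g(X,e)$ and $H_g(X,e)$ are nonempty, irreducible,
and of dimension $re+(n-4)(1-g)$.
\end{thm}

{\it Remark:} Every smooth hypersurface of degree $d\le n$, with $n\ge3$, contains a family of lines
of dimension at least $2n-3-d$.
If $e\ge g+1$, the degree-$e$ maps from $B$ to a line form a family of dimension at least $2e+1-g$.
The covers of lines thus give
$$\dim\Mor_e(B,X)-\mu(e)\ge(n-2)g-(r-2)(e-1).$$
If $d$ is $n-1$ or $n$, the right-hand side is positive for all $g\ge1$ and $e\ge g+1$.
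So (2) fails for these values of~$d$.
If $3\le d\le n-2$, it is positive whenever $g\le e-1<(n-2)g/(r-2)$.
So the bound on $e$ in~(2) must grow at least linearly in~$g$.
We do not claim that the constant $8n^2$ is optimal.

The main step toward (2) is an estimate that holds in every degree. For $m\ge0$, let
$$\cN_{e,m}\subset\Mor_e(B,X)$$
be the closed subset of maps $f$ such that $H^1(B;f^*TX(-D))\ne0$
for some effective divisor $D$ of degree~$m$.
Outside of $\cN_{e,0}$, the scheme $\Mor_e(B,X)$ is smooth of dimension~$\mu(e)$;
see \cite[Section~II.1]{Ko}.

\begin{thm}
\label{obs_thm}
Suppose $X$ is admissible and $B$ is a smooth connected projective curve of genus $g\ge1$.
For all $e,m\ge0$,
$$\dim\cN_{e,m}\le\Big(1-\frac1{2n}\Big)re+(2n-1)g+(n-1)m-1.$$
\end{thm}

\subsection{Outline of the Proof}
\label{outline_subs}

We compactify spaces of maps by the stable quotients of~\cite{MOP}.
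With one marked point on~$B$, a degenerate domain is $B$ with a single chain of rational curves attached.
A family of maps can be degenerated, losing one dimension for each new component,
until every link of the chain moves in a complete family.

Suppose the graphs of the original maps do not fill out $B\times X$.
Then the links stay in a proper subvariety of~$X$.
We compare the dimension of each family of links with the average of the dimensions of
the loci swept out by its two ends.
Conditions (A1) and~(A2) force every link to fall short of its expected contribution
by at least~$1/2$; see Lemma~\ref{link_lmm}.
Summing along the chain gives a deficit proportional to~$e$; see Proposition~\ref{nondom_prp}.
This is an explicit counterpart of the absence of accumulating subvarieties
proved in~\cite{JLR}, also by Bend-and-Break.
That large families of non-free curves should be traced to auxiliary varieties mapping to $X$
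is the guiding principle of~\cite{LRT}.
Here we do this by fixing the values of the maps at $2g-1+m$ points,
which yields Theorem~\ref{obs_thm}.
The results of \cite{JLR} and~\cite{LRT} are not used.

Irreducibility is deduced in Section~\ref{main_sec}.
The cone of $V$-valued sections of line bundles on $B$ that satisfy the equation of~$X$ is connected.
By Theorem~\ref{obs_thm}, it is a local complete intersection which is smooth in codimension one.
It is thus irreducible, as in~\cite{Ha}.

The first part of Theorem~\ref{main_thm} is proved in Section~\ref{adm_sec}.
Condition (A1) is a form of the flatness theorem of~\cite{RY},
while (A2) is the additional input we need.
We obtain the two together by the method of~\cite{RY}, in which
a family of rational curves is made to break by moving the hypersurface
within the locus where the desired property fails.

\section{Moduli Spaces of Quasimaps}
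\label{qm_sec}

\subsection{Links and Chains}
\label{chain_subs}

In this section we describe the compact spaces used in the rest of the paper and
establish the forms of Bend-and-Break that we need.

A degree-$e$ {\it quasimap} from a pointed nodal curve $(C,p_1,\ldots,p_m)$ is a degree-$e$
line bundle $L$ on $C$ with a section $s\in H^0(C;L)\otimes V$ which does not vanish at
the nodes and the marked points.
It is {\it stable} if $\omega_C(p_1+\ldots+p_m)\otimes L^{\epsilon}$ is ample
for all rational $\epsilon>0$.
It {\it lies in $X_F$} if $F(s)=0$.
By \cite[Theorem~1]{MOP}, the stable genus-$g$ quasimaps form a proper Deligne-Mumford stack
$\ov Q_{g,m}(\Pn,e)$.
It has evaluation morphisms to $\Pn$ at the marked points and,
if $2g-2+m>0$, a stabilization morphism to $\ov{\mathcal M}_{g,m}$.
We use two cases of this construction.

First, let $\ov\Q_e=\ov Q_{0,2}(\Pn,e)$, with $e\ge1$.
The domain of an element of $\ov\Q_e$ is a chain of projective lines,
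each of positive degree, with a marked point at each end.
We call such an element a {\it chain}. It {\it starts} at $\ev_1$ and {\it ends} at~$\ev_2$.
A chain is a {\it link} if its domain is irreducible and is {\it broken} otherwise.
The links form an open substack $\Q_e$.
They are the polynomials
$$s=v_0+v_1z+\ldots+v_ez^e\in V[z],\qquad v_0,v_e\ne0,$$
up to rescaling $s$ and~$z$. Such a link starts at $[v_0]$ and ends at~$[v_e]$.
A chain is {\it tangent} to $(x,\La)$ if its first link satisfies $[v_0]=x$ and $v_1\in\La$.
This is a closed condition on~$\ov\Q_e$.
The links in $X_F$ tangent to $(x,\La)$ correspond to the orbits of $\C^*$,
acting by rescaling~$z$, on the open subset $v_e\ne0$ of $A_e(F,x,\La)$.
These orbits are one-dimensional.

Second, let $B$ be a smooth curve of genus $g\ge1$ and $b\in B$.
Denote by $\ov\Q_{B,e}$ the fiber of $\ov Q_{g,1}(\Pn,e)$ over the point $(B,b)$ of
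$\ov{\mathcal M}_{g,1}$.
Stability excludes unmarked rational tails.
Thus, an element of $\ov\Q_{B,e}$ is a quasimap from $(B,b)$ of some degree $e_0\ge0$,
followed by $\ell\ge0$ links of degrees $e_1,\ldots,e_{\ell}\ge1$, with $\sum e_i=e$.
The first link is attached at~$b$, and the marked point is the end of the last link.
The elements with $\ell=0$ form an open substack $\Q_{B,e}$, which contains $\Mor_e(B,\Pn)$.

The $\C^*$-action contracts $A_e(F,x,\La)$ to the point $s=\hat x$.
Every irreducible component thus contains this point, and
$\dim A_e(F,x,\La)$ is upper semicontinuous in $(F,x,\La)$.
The additive group $\C$ also acts on $A_e(F,x,\La)$, by
\begin{equation}\label{act_e}
s_c(z)=(1+cz)^e\,s\Big(\frac{z}{1+cz}\Big).
\end{equation}
The top coefficient of $s_c$ is $c^es(1/c)$ if $c\ne0$.
As this action preserves each irreducible component, we obtain the following.

\begin{lmm}
\label{rep_lmm}
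If $K$ is an irreducible component of $A_e(F,x,\La)$, then $v_e\ne0$ for a general $s\in K$.
If $W\subset\Pn$ is a closed subset which contains $[v_e]$ for a general $s\in K$,
then $s(z)\in\wh W$ for all $s\in K$ and $z\in\C$.
\end{lmm}

\subsection{Complete Families}
\label{complete_subs}

\begin{lmm}
\label{div_lmm}
Suppose $\Si$ is an irreducible closed substack of $\ov\Q_e$ or $\ov\Q_{B,e}$ and
the domain of its general element has $j$ nodes.
The elements of $\Si$ with more than $j$ nodes form a closed subset which is
empty or of pure codimension one.
\end{lmm}

\pf Near a point of $\Si$, each node of the corresponding curve has a smoothing parameter.
On each local branch of~$\Si$, exactly $j$ of these functions vanish identically.
The subset in question is the zero set of the product of the others. \eop

\begin{lmm}
\label{fin_lmm}
(1) If $\Ga\subset\ov\Q_e$ is closed and contained in $\Q_e$,
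the morphism $(\ev_1,\ev_2):\Ga\lra\Pn\times\Pn$ has finite fibers.\\
(2) If $\Ga\subset\ov\Q_{B,e}$ is closed and contained in $\Q_{B,e}$,
the morphism $\Ga\lra\Pic^e(B)\times\Pn$ sending $(L,s)$ to $(L,[s(b)])$ has finite fibers.
\end{lmm}

\pf Normalizing $v_0$ and $v_e$ identifies a fiber of $\Q_e\lra\Pn\times\Pn$ with
the quotient of $V^{e-1}$ by the $e$-th roots of unity.
Normalizing $s(b)$ identifies a nonempty fiber of $\Q_{B,e}\lra\Pic^e(B)\times\Pn$ with
an affine subspace of $H^0(B;L)\otimes V$.
Neither space contains a complete curve. \eop

The next lemma formalizes the idea in \cite{RY} of borrowing curves from nearby hypersurfaces.

\begin{lmm}
\label{borrow_lmm}
Let $P$ be a projective space, $S\subset P$ a closed subset, and
$\Si\subset P\times\ov\Q_e$ an irreducible closed substack with image $\cB\subset P$.
Suppose that $\Si$ contains broken chains and that all of them lie over~$S$.
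Suppose also that the image of $\Si$ under $(\ev_1,\ev_2)$ has dimension at most~$\rho$ and
that the fibers of $\Si\lra\cB$ have dimension at least~$\phi$, where $\phi\le\rho+1$. Then
$$\dim\cB\le\dim S+\rho+1-\phi.$$
\end{lmm}

\pf We can assume that $\dim\cB>\dim S$. Let $I\subset\ov\Q_e$ be the image of~$\Si$.
The fibers of $\Si\lra I$ are subsets of~$P$, and the fiber over a broken chain is contained in~$S$.
Thus, the general fiber has dimension at most $\dim S$.

Let $T\subset P$ be a general linear subspace of codimension $\dim S+1$.
It is disjoint from~$S$.
The part $\Si_T$ of $\Si$ over $T$ is nonempty, of dimension $\dim\Si-\dim S-1$,
and contains no broken chains.
The pairs $(\sigma,T)$ with $\sigma\in\Si_T$ form a Grassmann bundle over~$\Si$.
The pairs such that $\sigma$ is isolated in its fiber of $\Si_T\lra I$ form an open subset of this bundle.
This subset is nonempty, because $\codim T$ exceeds the dimension of the general fiber of $\Si\lra I$.
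For a general~$T$, the image of $\Si_T$ in $I$ therefore has the same dimension as~$\Si_T$.
By Lemma~\ref{fin_lmm}, this dimension is at most~$\rho$. Thus,
$$\dim\cB+\phi\le\dim\Si\le\dim S+1+\rho,$$
as claimed. \eop

\section{Rational Curves with Tangency Conditions}
\label{adm_sec}

\subsection{Preliminaries}
\label{admprelim_subs}

In this section we prove (1) of Theorem~\ref{main_thm}.
We bound the codimension of the locus of hypersurfaces that fail to be $e$-regular
by induction on~$e$.
The two geometric ingredients of the inductive step are obtained in this subsection.

For $k=1,2$, fix a flag $(x,\La)$ of codimension~$k$.
Let $\cP_k\subset\cP$ be the linear subspace of the forms to which it is tangent. Let
$$\cB_{k,e}\subset\cP_k$$
be the closed subset of the forms that are not $i$-regular at $(x,\La)$ for some $i\le e$.
The group $G=\PGL(V)$ acts transitively on the flags of codimension~$k$, with a parabolic stabilizer.
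The variety $\cI_k$ of all pairs consisting of a form and a tangent flag of codimension~$k$ is
a homogeneous bundle over the flag variety with fiber~$\cP_k$.
Counting parameters gives
\begin{equation}\label{dimI_e}
\dim\cI_1=\dim\cP+n-1,\qquad \dim\cI_2=\dim\cP+2n-3.
\end{equation}
Let $\cS_0\subset\cP$ be the locus of hypersurfaces with infinitely many singular points and put
$$\cS_e=\cS_0\cup G\cdot\cB_{1,e}.$$
These are closed $G$-invariant subsets of~$\cP$.

\begin{lmm}
\label{broken_lmm}
Suppose $k\in\{1,2\}$, $e\ge2$, and $F\in\cP_k$ lies in neither $\cS_{e-1}$ nor $\cB_{k,e-1}$.
The broken degree-$e$ chains in $X_F$ tangent to $(x,\La)$ form a set of
dimension at most $re-k-1$.
\end{lmm}

\pf For $y\in X_F$, let $\varepsilon(y)=1$ if $y$ is singular and $\varepsilon(y)=0$ otherwise.
If $i<e$, then
\begin{equation}\label{Abd_e}
\dim A_i(F,x,\La)=ri+1-k,\qquad \dim A_i(F,y,V)\le ri+\varepsilon(y).
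\end{equation}
The first statement holds by assumption.
At a smooth point~$y$, the vector $v_1$ necessarily lies in $\ker dF_{\hat y}$,
and the second statement is $i$-regularity.
At a singular point, every flag $(y,\La')$ of codimension one is tangent to~$F$.
The set $A_i(F,y,\La')$ is cut out of $A_i(F,y,V)$ by one equation and meets every component.
This gives the second statement in this case as well.

Let $A$ be one of the sets in~\eqref{Abd_e} and $\kappa\ge ri-1$ the corresponding right-hand side.
We claim that the elements of $A$ with $v_i\ne0$ and $[v_i]$ singular form a set of
dimension at most $\kappa-1$.
Otherwise, since $X_F$ has finitely many singular points, $[v_i]$ would be constant on
a dense subset of a component $K\subset A$ of dimension~$\kappa$.
By Lemma~\ref{rep_lmm}, every $s\in K$ would then be a scalar polynomial times~$s(0)$.
This gives $\kappa\le i$, contrary to $r\ge3$.

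Consider now the chains with $\ell\ge2$ links of fixed degrees $e_1,\ldots,e_{\ell}$ such that
$\varepsilon$ takes a fixed value $\varepsilon_j$ at the end of the $j$-th link.
By the above, the first link depends on at most $re_1-k-\varepsilon_1$ parameters.
Given its start, the $j$-th link with $j\ge2$ depends on at most
$re_j-1+\varepsilon_{j-1}-\varepsilon_j$ parameters.
The total is at most $re-k-(\ell-1)$. \eop

\begin{lmm}
\label{family_lmm}
Suppose $k\in\{1,2\}$, $e\ge2$, and $\cB$ is an irreducible component of $\cB_{k,e}$
not contained in $\cB_{k,e-1}$.
There exists an irreducible closed substack $\Si\subset\cB\times\ov\Q_e$,
invariant under the stabilizer of $(x,\La)$ in $G$, such that\\
(1) the fiber of $\Si$ over each $F\in\cB$ is nonempty, consists of chains in $X_F$
tangent to $(x,\La)$, and has all components of dimension at least $re+1-k$;\\
(2) $\Si$ contains broken chains;\\
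(3) all of them lie over $\cS_{e-1}\cup\cB_{k,e-1}$.
\end{lmm}

\pf (1) Consider the variety of the pairs $(F,s)$ with $F\in\cB$ and $s\in A_e(F,x,\La)$.
It has an irreducible component $\cK$ that dominates $\cB$ with fibers of dimension at least $re+2-k$.
Let $G'\subset\GL(V)$ be the subgroup fixing $\hat x$ and preserving~$\La$.
It is connected and surjects onto the stabilizer of the flag in~$G$.
Thus, $\cK$ is preserved by~$G'$, by~$\C^*$, and by the action~\eqref{act_e}.
In particular, $v_e\ne0$ on a dense open subset of~$\cK$.
We take $\Si$ to be the closure of the image of this subset in $\cB\times\ov\Q_e$.
It surjects onto~$\cB$, and $\dim\Si\ge\dim\cB+re+1-k$.

(2) Since $re+2-k>e$, we can choose $(F,s)\in\cK$ so that $v_e\ne0$ and
$s$ is not a scalar polynomial times~$\hat x$.
The polynomials $\lambda\circ s$, with $\lambda\in V^*$ and $\lambda(\hat x)=1$,
then form an affine space of positive dimension.
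The polynomials $(1+cz)^e$ form an irreducible curve which is not a line.
We can therefore choose $\lambda$ so that $\lambda\circ s$ has degree~$e$ and
at least two distinct roots.
Let $u_1\ne u_2$ be the reciprocals of two of its roots.

For $\tau\ne0$, the linear map
$$v\lra\lambda(v)\hat x+\tau\big(v-\lambda(v)\hat x\big)$$
is an element of~$G'$.
As $\tau\to0$, the image of $s_c$ under this map tends to $(\lambda\circ s_c)\hat x$.
For all but finitely many~$c$, this limit is a degree-$e$ link from $x$ to~$x$.
It lies in the image $I\subset\ov\Q_e$ of~$\Si$, because $I$ is closed.
The reciprocals of the roots of $\lambda\circ s_c$ include $u_1-c$ and $u_2-c$.
Their ratio is not constant, so we obtain infinitely many distinct links in this way.
By Lemma~\ref{fin_lmm}, $I$ is not contained in~$\Q_e$.

(3) If the fiber of $\Si$ over $F$ contains a broken chain, then by~(1) and Lemma~\ref{div_lmm}
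it contains a family of broken chains of dimension at least $re-k$.
The claim now follows from Lemma~\ref{broken_lmm}. \eop

\subsection{Initial Data}
\label{init_subs}

In this subsection we estimate the codimensions of $\cB_{k,1}$ and~$\cS_0$.
We use two standard bounds on the number of conditions an irreducible projective variety $Y$
imposes on the forms of degree~$j$.
This number is at least $\binom{\dim Y+j}{j}$, as can be seen from a finite linear projection.
If $Y$ spans a $\PP^q$, it is also at least $jq+1$.
Indeed, the linear forms have $q+1$ distinct orders of vanishing at a smooth point of
an irreducible curve in $Y$ spanning $\PP^q$, and
there are at least $jq+1$ distinct sums of $j$ such orders.

The first estimate below is contained in~\cite{RY}.
For the second, we sort curves by their linear spans, following~\cite{Pu}.

\begin{lmm}
\label{lines_lmm}
We have
$$\codim_{\cP_1}\cB_{1,1}\ge\binom n2,\qquad
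\codim_{\cP_2}\cB_{2,1}\ge\binom{n-2}2+2.$$
\end{lmm}

\pf Choose coordinates with $\hat x=(1,0,\ldots,0)$ and write
$$F=\sum_{j=1}^dx_0^{d-j}f_j(x_1,\ldots,x_n).$$
Let $\La'=\La\cap\{x_0=0\}$. The form $f_1$ vanishes on~$\La'$,
while the restrictions of $f_2,\ldots,f_d$ to $\La'$ are arbitrary.
The set $A_1(F,x,\La)$ is the product of $\C\hat x$ with the common zero set of these restrictions.
Thus, $F$ is $1$-regular if and only if they form a regular sequence on
$\PP\La'=\PP^{n-1-k}$.

If the sequence first fails to be regular at~$f_j$, then $f_j$ vanishes on one of
finitely many varieties of dimension $n+1-k-j$ determined by the preceding forms.
This happens in codimension at least $\binom{n+1-k}{j}$.
For $k=1$, this is at least $\binom n2$, since $2\le j\le n-2$.
For $k=2$ and $j\le n-3$, it is at least $\binom{n-1}2\ge\binom{n-2}2+2$.

It remains to consider $k=2$ and $j=d=n-2$.
Then $\PP\La'=\PP^{d-1}$, the forms $f_2,\ldots,f_{d-1}$ cut out a curve,
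and $f_d$ vanishes on an irreducible component $Y$ of this curve.
Suppose $Y$ spans a linear space $\Pi$ of dimension $q\ge1$, and put $t=d-1-q$.
Choose irreducible varieties
$$\Pi=Y_1\supset Y_2\supset\ldots\supset Y_{d-1}\supset Y$$
so that $Y_j$ is a component of $Y_{j-1}\cap\{f_j=0\}$. All of them span~$\Pi$.
The dimension drops at most $q-1$ times,
so $f_j$ vanishes on $Y_{j-1}$ for at least $t$ of the indices $j=2,\ldots,d-1$.
For fixed $\Pi$ and $f_2,\ldots,f_{j-1}$, there are finitely many possibilities for~$Y_{j-1}$.
Since $\Pi$ varies in a Grassmannian of dimension $(q+1)t$,
the tuples $(f_2,\ldots,f_{d-1})$ in question have codimension at least
$$\sum_{j=2}^{t+1}(jq+1)-(q+1)t=q\binom{t+1}2.$$
The vanishing of $f_d$ on $Y$ imposes at least $dq+1$ further conditions. Finally,
$$\binom d2=\binom{t+1}2+\sum_{i=t+1}^{d-1}i\le\binom{t+1}2+q(d-1).$$
The total codimension is thus at least $\binom d2+q+1\ge\binom{n-2}2+2$. \eop

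\begin{lmm}
\label{sing_lmm}
If $d\ge5$ and $h=\lfloor(d-1)/2\rfloor$, then $\codim_{\cP}\cS_0\ge2(h-1)n+6$.
\end{lmm}

\pf Being singular along a given line imposes $nd+1$ conditions.
The hypersurfaces singular along some line thus have codimension at least
$n(d-2)+3\ge2(h-1)n+6$.

Suppose $X_F$ is singular along an irreducible curve $Y$ spanning a $\PP^q$, with $2\le q\le n$.
Let $m=hq+1$. A general $m$-tuple of points of $Y$ imposes independent conditions on
the forms of degree~$h$.
For any $m$-tuple with this property, being singular at all of its points imposes
$m(n+1)$ independent conditions on the forms of degree~$d$.
To see this, multiply the square of a degree-$h$ form vanishing at all points but one
by arbitrary forms of degree $d-2h\ge1$.
The $m$-tuples lying in some $\PP^q$ depend on at most $(q+1)(n-q)+mq$ parameters,
and $F$ arises from an $m$-dimensional family of them.
The codimension of the locus of such $F$ is thus at least
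$$m(n+1)-(q+1)(n-q)-mq+m=(h-1)q(n-q)+2hq+2.$$
This is a concave function of~$q$.
Its values at $q=2$ and $q=n$ are $2(h-1)n+6$ and $2hn+2$. \eop

The codimensions required by the induction are
\begin{equation}\label{alga_e}
\alpha_e=n-1+\sum_{i=e+1}^E(2n+1-ri),\qquad
\gamma_e=n+\sum_{i=e+1}^E(n+2-ri),\qquad 1\le e\le E.
\end{equation}
All summands are positive, because $rE\le n-1$.

\begin{lmm}
\label{num_lmm}
We have $\codim_{\cP_2}\cB_{2,1}\ge\gamma_1$.
If $E\ge2$, then $\codim_{\cP}\cS_1\ge\alpha_1$.
\end{lmm}

\pf Since $r\ge3$,
\begin{align*}
\alpha_1&\le n-1+(E-1)(2n+1)-\tfrac32(E-1)(E+2),\\
\gamma_1&\le n+(E-1)(n+2)-\tfrac32(E-1)(E+2).
\end{align*}
Both right-hand sides increase with $E$ on the real interval $[1,(n-1)/3]$.
Evaluating at the right endpoint gives
$$\alpha_1\le\binom{n-1}2,\qquad \gamma_1\le\frac{n^2+n+4}6.$$
The last expression is at most $\binom{n-2}2+2$ if $n\ge6$.
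If $n=5$, then $E=1$ and $\gamma_1=5=\binom32+2$.
The first claim thus follows from Lemma~\ref{lines_lmm}.

By \eqref{dimI_e} and Lemma~\ref{lines_lmm},
\begin{equation}\label{GB_e}
\codim_{\cP}\,G\cdot\cB_{1,1}\ge\binom n2-(n-1)=\binom{n-1}2\ge\alpha_1.
\end{equation}
Suppose $E\ge2$. Then $d\ge r(E-1)+2\ge5$.
By Lemma~\ref{sing_lmm}, it remains to check that $\alpha_1\le2(h-1)n+6$.
Since $\alpha_1\le(2E-1)n$, this holds if $h\ge E+1$.
Otherwise, $r(E-1)+2\le d\le2E+2$, which leaves four cases:
$$\begin{array}{c|cccc}
(n,d)&(7,5)&(8,6)&(9,6)&(10,8)\\ \hline
\alpha_1&15&18&19&36\\
2(h-1)n+6&20&22&24&46
\end{array}$$
The inequality holds in each of them. \eop

\subsection{Inductive Estimate}
\label{ind_subs}

Suppose $E\ge2$. We show that for every $e=1,\ldots,E$\\
${}\quad$ ($I1$) $\codim_{\cP}\cS_e\ge\alpha_e$;\\
${}\quad$ ($I2$) $\codim_{\cP_2}\cB_{2,e}\ge\gamma_e$.\\
For $e=1$, this is Lemma~\ref{num_lmm}.
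Let $2\le e\le E$ and assume both statements for $e-1$.

We begin with ($I1$).
Let $\cB$ be a component of $\cB_{1,e}$ not contained in $\cB_{1,e-1}$ and
let $\Si$ be as in Lemma~\ref{family_lmm}.
Since $\Si$ is invariant under a parabolic subgroup,
$G\cdot\Si$ is an irreducible closed substack of $\cP\times\ov\Q_e$.
Its fibers over $G\cdot\cB$ have dimension at least~$re$.
It contains broken chains, and they all lie over~$\cS_{e-1}$.
Lemma~\ref{borrow_lmm}, with $\rho=2n$ and $\phi=re$, gives
$$\codim_{\cP}\,G\cdot\cB\ge\alpha_{e-1}-(2n+1-re)=\alpha_e.$$
Since $\alpha_{e-1}\ge\alpha_e$, this establishes~($I1$).

We now turn to ($I2$).
Every fiber of $\cI_2\lra\cP$ has dimension at most $(n-1)+2(n-2)=3n-5$.
By~\eqref{dimI_e}, the preimage of $\cS_{e-1}$ in $\cI_2$ thus has codimension at least
$\alpha_{e-1}-(n-2)$.
As this preimage is $G$-invariant, the same bound applies to $\cS_{e-1}\cap\cP_2$ in~$\cP_2$.
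By~\eqref{alga_e},
$$\alpha_{e-1}-\gamma_{e-1}=(E-e+1)(n-1)-1\ge n-2.$$
It follows that the closed subset
$$S=(\cS_{e-1}\cap\cP_2)\cup\cB_{2,e-1}$$
has codimension at least $\gamma_{e-1}$ in~$\cP_2$.
Let $\cB$ be a component of $\cB_{2,e}$ not contained in $\cB_{2,e-1}$ and
let $\Si$ be as in Lemma~\ref{family_lmm}.
All chains in $\Si$ start at~$x$.
Lemma~\ref{borrow_lmm} thus applies with $P=\cP_2$, $\rho=n$, and $\phi=re-1$. It gives
$$\codim_{\cP_2}\cB\ge\gamma_{e-1}-(n+2-re)=\gamma_e.$$
This establishes ($I2$) and completes the induction.

We conclude that
$$G\cdot\cB_{1,E}\ne\cP\qquad\hbox{and}\qquad \codim_{\cP_2}\cB_{2,E}\ge n.$$
If $E=1$, these two statements hold by \eqref{GB_e} and Lemma~\ref{num_lmm}.
The first says that a general $F$ satisfies~(A1).
By the second and~\eqref{dimI_e}, the closed subset of $\cI_2$ where $e$-regularity fails
for some $e\le E$ has dimension at most $\dim\cP+n-3$.
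Its fiber over a general $F$ thus has dimension at most $n-3$, which is~(A2).
This proves (1) of Theorem~\ref{main_thm}.

\section{Families of Positive-Genus Maps}
\label{maps_sec}

\subsection{Links in a Proper Subvariety}
\label{link_subs}

In this section we prove Theorem~\ref{obs_thm}.
For the rest of the paper, $X=X_F$ is admissible and
$B$ is a smooth connected projective curve of genus $g\ge1$. Let
$$\theta=1-\frac1{2n}.$$
The following lemma is the only place where (A1) and (A2) are used.

\begin{lmm}
\label{link_lmm}
Suppose $\Ga\subset\ov\Q_e$ is an irreducible closed substack consisting of links in~$X$.
Let $w$ and $w'$ be the dimensions of $W=\ev_1(\Ga)$ and $W'=\ev_2(\Ga)$.
If $w,w'\le n-2$, then
$$\dim\Ga+1\le\frac{w+w'}2+\theta re.$$
\end{lmm}

\pf Suppose first that $re\ge n$. By Lemma~\ref{fin_lmm},
$$\dim\Ga+1\le w+w'+1\le\frac{w+w'}2+n-1,$$
and $n-1\le\theta re$.

Suppose next that $re\le n-1$, i.e.~$e\le E$. It is enough to show that
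\begin{equation}\label{half_e}
\dim\Ga+1\le\frac{w+w'}2+re-\frac12.
\end{equation}
Interchanging the marked points if necessary, we can assume that $w\le w'$.
By~(A1), $\dim A_e(F,x,V)=re$ for every $x\in X$. Thus,
\begin{equation}\label{fib_e}
\dim\Ga+1\le w+re.
\end{equation}
This implies \eqref{half_e}, unless $w=w'$ and \eqref{fib_e} is an equality.

Assume that this is the case, and let $x\in W$ be general.
The links in $\Ga$ starting at $x$ form a family of dimension $re-1$.
Its preimage in $A_e(F,x,V)$ has dimension~$re$ and
so contains a dense subset of an irreducible component~$K$.
By Lemma~\ref{rep_lmm}, $s(z)\in\wh W'$ for all $s\in K$ and $z\in\C$.
Taking $z=0$ shows that $W\subset W'$. Since $w=w'$, it follows that $W=W'$.
Differentiating at $z=0$, we then find that $v_1\in T_{\hat x}\wh W$ for all $s\in K$.
Thus, $K\subset A_e(F,x,\La)$ for every subspace $\La\subset V$ of codimension two such that
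$$T_{\hat x}\wh W\subset\La\subset\ker dF_{\hat x}.$$
Since $\dim K=re$, the form $F$ is not $e$-regular at any such flag $(x,\La)$.
For a given~$x$, these subspaces form a projective space of dimension $n-2-w\ge0$.
As $x$ varies, we obtain a family of flags of dimension $n-2$, contrary to~(A2). \eop

\subsection{Non-Dominant Families}
\label{nondom_subs}

\begin{prp}
\label{nondom_prp}
Suppose $e\ge0$ and $N\subset\Mor_e(B,X)$ is an irreducible locally closed subset.
If the morphism
\begin{equation}\label{graph_e}
B\times N\lra B\times X,\qquad (t,f)\lra\big(t,f(t)\big),
\end{equation}
is not dominant, then $\dim N\le\theta re+g+n-2$.
\end{prp}

\pf Let $\cY\subset B\times X$ be the closure of the image of~\eqref{graph_e}.
Choose $b\in B$ so that the fiber $Z$ of $\cY$ over $b$ is a proper subset of~$X$.
Let $\Si$ be the closure of $N$ in the corresponding stack $\ov\Q_{B,e}$.
The universal curve over $\Si$ maps to~$B$, contracting the links to~$b$.
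Away from the zeros of the universal section, it also maps to~$\Pn$.
The part of the universal curve lying over $N$ is dense, by flatness.
The resulting map to $B\times\Pn$ thus takes values in~$\cY$.
In particular, all links of the elements of $\Si$ lie in~$X$,
and all nodes and marked points are mapped to~$Z$.

If the number of nodes is not constant on~$\Si$, replace $\Si$ by
an irreducible component of the locus where it exceeds its general value.
By Lemma~\ref{div_lmm}, this lowers the dimension by exactly one.
It raises the number of links by at least one.
After finitely many steps, we arrive at an irreducible closed substack $\Si'\subset\Si$,
all elements of which have the same number $\ell$ of links, such that
\begin{equation}\label{break_e}
\dim N\le\dim\Si'+\ell.
\end{equation}
The degrees $e_0,\ldots,e_{\ell}$ are constant on~$\Si'$.
Restriction to the components of the domain gives a morphism
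$$\Si'\lra\Q_{B,e_0}\times\Q_{e_1}\times\ldots\times\Q_{e_{\ell}},$$
which is injective on points.
Let $\Ga_i$ be the image of $\Si'$ in the $i$-th factor, for $i=0,\ldots,\ell$.
It is irreducible and proper.
Let $W_0$ be the image of $\Ga_0$ under the evaluation at~$b$.
For $i\ge1$, let $W_i=\ev_2(\Ga_i)$; then $\ev_1(\Ga_i)=W_{i-1}$.
Each $W_i$ is contained in~$Z$, so its dimension $w_i$ is at most $n-2$.

By Lemma~\ref{fin_lmm}, $\dim\Ga_0\le g+w_0$.
Given the components preceding it, the $i$-th link of a general element of $\Si'$
varies in a general fiber of $\Ga_i\lra W_{i-1}$.
Combining this with \eqref{break_e} and Lemma~\ref{link_lmm}, we obtain
\begin{align*}
\dim N&\le g+w_0+\sum_{i=1}^{\ell}\big(\dim\Ga_i+1-w_{i-1}\big)\\
&\le g+w_0+\sum_{i=1}^{\ell}\Big(\frac{w_i-w_{i-1}}2+\theta re_i\Big)
\le g+\frac{w_0+w_{\ell}}2+\theta re.
\end{align*}
This implies the claim. \eop

\subsection{Obstructed Maps}
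\label{obs_subs}

We now deduce Theorem~\ref{obs_thm}.
Fix a divisor $D'$ on $B$ consisting of $2g-1+m$ distinct points.
Let $N$ be an irreducible component of a fiber of the evaluation morphism
\begin{equation}\label{evD_e}
\cN_{e,m}\lra X^{2g-1+m}
\end{equation}
at these points.
For every $f\in N$, the tangent space $T_fN$ is contained in $H^0(B;f^*TX(-D'))$.

By Serre duality, for every $f\in N$ there exist an effective divisor $D$ of degree~$m$ and
a nonzero homomorphism
$$\varphi:f^*TX\lra K_B(D).$$
The line bundle $K_B(D-D')$ has degree~$-1$. Thus, $\varphi$ annihilates every element of~$T_fN$.
The evaluation map $T_fN\lra T_{f(t)}X$ is therefore not surjective at any point $t$
where $\varphi$ is nonzero.
It follows that the differential of~\eqref{graph_e} fails to be surjective on
a dense subset of $B\times N$.
By generic smoothness, \eqref{graph_e} is not dominant.

Proposition~\ref{nondom_prp} now bounds the dimension of every fiber of~\eqref{evD_e}. Thus,
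$$\dim\cN_{e,m}\le\theta re+g+n-2+(n-1)(2g-1+m)=\theta re+(2n-1)g+(n-1)m-1,$$
which is the claim of Theorem~\ref{obs_thm}.

\section{Proof of Theorem~\ref{main_thm}}
\label{main_sec}

\subsection{The Cone of Sections}
\label{cone_subs}

In this section we establish the last two parts of Theorem~\ref{main_thm}. For $i\ge0$, put
$$\nu(i)=\theta ri+(2n-1)g-1.$$
By Theorem~\ref{obs_thm},
\begin{equation}\label{all_e}
\dim\Mor_i(B,X)\le\max\big(\mu(i),\nu(i)\big)\qquad\forall\,i\ge0.
\end{equation}
Suppose $re\ge8n^2g$. Then $e\ge2g-1$ and
\begin{equation}\label{gap_e}
\mu(e)-\nu(e)=\frac{re}{2n}-(3n-2)g+n\ge(n+2)g+n\ge2n+2.
\end{equation}

Let $\cL$ be a Poincar\'e line bundle on $B\times\Pic^e(B)$ and
$\pi$ the projection to $\Pic^e(B)$.
The sheaves $\pi_*\cL$ and $\pi_*\cL^d$ are vector bundles of ranks $e+1-g$ and $de+1-g$,
and their formation commutes with base change.
Let $\cC$ be the subscheme of the total space of $\pi_*\cL\otimes V$ defined by $F(s)=0$.
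It is locally cut out of a smooth variety by $de+1-g$ equations.
Every component of $\cC$ thus has dimension at least
\begin{equation}\label{low_e}
g+(n+1)(e+1-g)-(de+1-g)=\mu(e)+1.
\end{equation}
The scheme $\cC$ contains the zero section and is preserved by scalar multiplication.
It is therefore nonempty and connected.

The nowhere vanishing sections form an open subscheme $\cC^0\subset\cC$,
which is a $\C^*$-torsor over $\Mor_e(B,X)$.
A nonzero section that vanishes on a divisor of degree $j\ge1$ is determined up to scale by
this divisor and a map of degree $e-j$ to~$X$.
By \eqref{all_e} and~\eqref{gap_e}, such sections form a set of dimension at most
\begin{align*}
j+1+\max\big(\mu(e-j),\nu(e-j)\big)
&\le1+\max\big(\mu(e)-(r-1)j,\,\nu(e)\big)\\
&\le\mu(e)-1.
\end{align*}
Here we have used $\theta r\ge1$ and $r\ge3$.
The zero section has dimension $g\le\mu(e)-1$.
The part of $\cC^0$ over $\cN_{e,0}$ has dimension at most $\nu(e)+1\le\mu(e)-1$.

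Thus, outside of a closed subset of dimension at most $\mu(e)-1$,
the scheme $\cC$ is smooth of dimension $\mu(e)+1$.
By~\eqref{low_e}, $\cC$ is of pure dimension $\mu(e)+1$.
It is then a local complete intersection, and so is Cohen-Macaulay.
Since it is smooth in codimension one, it is normal by Serre's criterion.
Being connected, $\cC$ is irreducible, and $\cC^0$ is dense in it.

It follows that $\Mor_e(B,X)$ is a nonempty, irreducible, reduced local complete intersection
of dimension~$\mu(e)$.
By~\eqref{gap_e}, its singular locus has codimension at least~$4$.
A local complete intersection that is regular in codimension at most~$3$ is locally factorial,
by \cite[Expos\'e~XI, Corollaire~3.14]{SGA}.
This proves (2) of Theorem~\ref{main_thm}.

\subsection{Variation of the Domain}
\label{vary_subs}

The stack $\mathcal M_g$ of smooth connected genus-$g$ curves is smooth and irreducible,
of dimension $3g-3$. For $g=1$, it is an Artin stack and we use its dimension as such.
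By deformation theory, every irreducible component of $\M_g(X,e)$ has dimension at least
$$\mu(e)+3g-3=re+(n-4)(1-g).$$
By Subsection~\ref{cone_subs}, every fiber of $\M_g(X,e)\lra\mathcal M_g$ is
nonempty, irreducible, and of dimension~$\mu(e)$.
Each component therefore dominates $\mathcal M_g$ and contains the entire general fiber.
Thus, there is exactly one component, and it has the above dimension.

It remains to show that the open substack $H_g(X,e)$ is nonempty.
By Theorem~\ref{obs_thm} and~\eqref{gap_e},
$$\dim\cN_{e,2}\le\nu(e)+2(n-1)<\mu(e).$$
The complement $U$ of $\cN_{e,2}$ in $\Mor_e(B,X)$ is thus a nonempty smooth variety.
For every effective divisor $D$ of degree two on~$B$, the restriction morphism
$U\lra\Mor(D,X)$ is smooth, because $H^1(B;f^*TX(-D))=0$ for all $f\in U$.
The constant maps have codimension $n-1\ge4$ in $\Mor(D,X)$,
while $D$ varies in a two-dimensional family.
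A general $f\in U$ is therefore constant on no such~$D$, i.e.~it is an embedding.
This proves (3) of Theorem~\ref{main_thm}.

\end{document}
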